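# The decomposition theorem without independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hu, Wang and Wu proved a decomposition theorem and a convex hull bound for canonical processes generated by independent symmetric variables with log-concave tails. We prove both results for all unconditional log-concave random vectors, with universal constants and no independence assumption. A single decomposition of the index set works for all these vectors at once. As a consequence, domination of one-dimensional moments by an unconditional log-concave vector implies domination in convex order. The proof combines a four-function Prékopa–Leindler inequality with a selector theorem for dependent random sets.

## 1. Introduction

Let $\mathbb I$ be $\{1,\dots,n\}$ or $\mathbb N$, and let $\ell_2=\ell_2(\mathbb I)$. We call $X=(X_i)_{i\in\mathbb I}$ *unconditional log-concave* if every finite subvector has a log-concave law that is invariant under sign changes of the coordinates. The uniform distribution on any unconditional convex body is an example. Let $\mathcal U$ be the class of such $X$, normalized by $\mathbb EX_i^2=1$.

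For $t\in\ell_2$ put $X_t=\sum_it_iX_i$. For nonempty $T\subset\ell_2$ put
$$S_X(T)=\mathbb E\sup_{t\in T}X_t,\qquad S_X^+(T)=\mathbb E\sup_{t\in T}\sum_i|t_i||X_i|.$$
Expected suprema are understood as suprema over finite subsets of $T$. We write $b(T)=S_\varepsilon(T)$, where the $\varepsilon_i$ are independent random signs. The letters $c,C$ denote positive universal constants, and $\asymp$ denotes equivalence up to such constants.

An increasing sequence of partitions $(\mathcal A_k)$ of $T$ is *admissible* if $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$. As usual,
$$\gamma_\alpha(T,d)=\inf_{(\mathcal A_k)}\sup_{t\in T}\sum_{k\ge0}2^{k/\alpha}\operatorname{diam}_d\mathcal A_k(t),\qquad \gamma_{\exp}(T)=\gamma_2(T,\|\cdot\|_2)+\gamma_1(T,\|\cdot\|_\infty).$$

### Previous results

Bednorz and Latała [1] characterized $b(T)$. Hu, Wang and Wu [2, Theorem 1.1 and Section 6] treated normalized **independent** symmetric variables with log-concave tails, and proved
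$$S_X(T)\asymp\inf_{T\subset T_1+T_2}\big\{S_X^+(T_1)+\gamma_{\exp}(T_2)\big\},\tag{1.1}$$
$$S_X(T)\asymp\inf\Big\{\sup_{j\ge1}\|X_{s_j}\|_{\log(e+j)}:\ T-T\subset\overline{\operatorname{conv}}\{\pm s_j:j\ge1\}\Big\}.\tag{1.2}$$
Formula (1.2) answers a question of Latała for that class. They also gave a partition formula built from the marginal tails. Related majorizing measure formulas are in [3, 4].

Much less was known for dependent $X\in\mathcal U$. The classical bounds $c\,b(T)\le S_X(T)\le C\gamma_{\exp}(T)$ can differ by a factor $\log n$. Latała [5] conjectured Sudakov minoration for log-concave vectors and proved partial results. Bednorz, Martynek and Meller [6] recently presented a proof for the class $\mathcal U$, which they describe as a proof candidate. Sudakov minoration is a lower bound at a single scale. To our knowledge, no dimension-free two-sided description of $S_X(T)$ was known on $\mathcal U$.

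### New results

**Theorem 1 (decomposition).** Formula (1.1) holds for every $X\in\mathcal U$. Moreover, for every nonempty $T\subset\ell_2$ there are sets $T_1,T_2\subset \ell_2$, depending only on $T$, such that $T\subset T_1+T_2$ and
$$S_X^+(T_1)+\gamma_{\exp}(T_2)\le CS_X(T)\qquad\text{for all }X\in\mathcal U.$$

**Theorem 2 (convex hulls).** Formula (1.2) holds for every $X\in\mathcal U$. More generally, if $S_X(T)<\infty$ and $p\ge1$, there are $s_j\in\ell_2$ such that
$$T\subset\overline{\operatorname{conv}}\{\pm s_j:j\ge1\},\qquad \|X_{s_j}\|_{p+\log j}\le C\Big(S_X(T)+\sup_{t\in T}\|X_t\|_p\Big).$$

Theorem 1 rests on the following inequality.

**Theorem 3 (symmetrization).** For $X\in\mathcal U$ and nonempty $T\subset\ell_2$,
$$S_X^+(T)\le C\Big(S_X(T)+\sup_{t\in T}\|t\|_1\Big).$$

For independent coordinates this is the Giné–Zinn inequality (see [7]). Its usual proof exchanges single coordinates between two copies of $X$, which is not possible here.

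**Corollary 4 (convex order).** Let $X\in\mathcal U$ take values in $\mathbb R^n$. Let $Y$ be any centered random vector in $\mathbb R^n$ with $\|Y_t\|_p\le\|X_t\|_p$ for all $t$ and all even integers $p\ge2$. Then $\mathbb E\varphi(Y)\le\mathbb E\varphi(CX)$ for every convex $\varphi:\mathbb R^n\to\mathbb R$.

For Gaussian $X$ this is van Handel's theorem [8].

A union bound in Theorem 2 also gives the comparison of weak and strong moments on $\mathcal U$. For that problem see [9] and the recent preprint [10]; we claim no priority for this consequence.

Section 7 shows that Theorems 1 and 2 contain the results (1.1) and (1.2) of [2]. It also shows that no formula using only the marginals can hold on $\mathcal U$, and that unconditionality cannot be dropped from Theorem 1. We do not decide whether Theorem 2 holds without unconditionality.

### Method and credit

Log-concavity enters mainly through a shift inequality (Section 3). Informally, one can force $|X|\ge y$, at a price given by the joint tail at $2y$, while enlarging the other coordinates by a factor of at most $4$. An entropy argument (Section 4) applies this at all scales and loses the constant factor only once.

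Theorem 9 is modelled on the selector theorem of Park and Pham [11], from which we take the use of fragments and of the ordering by weight. Posterior resampling in Lemma 10 comes from the entropic and Bayesian proofs of the spread lemma [12, 13]. Information costs are integrated over scales in [14]. Joint tails serve as witnesses in [6, 15], and Prékopa–Leindler inequalities with several functions on each side appear in [16].

## 2. Preliminaries

Inequalities, absolute values and integer parts of vectors are taken coordinatewise. We use the following standard facts.

**(F1) Borell's lemma.** For $q\ge p\ge1$ we have $\|X_t\|_q\le C(q/p)\|X_t\|_p$. In particular $\mathbb E|X_i|\ge c$.

**(F2) Contraction** [7]. For finite $T\subset\mathbb R^n$ and $1$-Lipschitz functions $\phi_i$,
$$\mathbb E\max_{t\in T}\sum_i\varepsilon_i\phi_i(t_i)\le b(T).$$
Since $X$ has the law of $(\varepsilon_i|X_i|)$, Jensen's inequality shows that deleting coordinates does not increase $S_X(T)$ or $\|X_t\|_p$. Together with contraction it gives $b(T)\le CS_X(T)$.

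**(F3) Generic chaining** [7]. If $\|X_t\|_p\le C(\sqrt p\|t\|_2+p\|t\|_\infty)$ for all $t$ and $p\ge1$, then $S_X(T)\le C\gamma_{\exp}(T)$.

**(F4) The Bernoulli theorem.** If $b(T)<\infty$, there are maps $a,v:T\to\ell_2$ with $t=a(t)+v(t)$ and
$$\sup_{t\in T}\|a(t)\|_1+\gamma_{\exp}(v(T))\le Cb(T).$$

This is (1.1) for random signs. With $\gamma_2$ in place of $\gamma_{\exp}$ it is the theorem of [1], and a standard truncation gives the stated form. Namely, let $d_k$ be the $k$th chaining increment of the $\gamma_2$ part. Move its coordinates of size greater than $2^{-k/2}\|d_k\|_2$ to the $\ell_1$ part. Their $\ell_1$ norm is at most $2^{k/2}\|d_k\|_2$, and the remainder $h_k$ satisfies $2^{k/2}\|h_k\|_2+2^k\|h_k\|_\infty\le2\cdot2^{k/2}\|d_k\|_2$.

For finitely supported $y\ge0$ define the joint tail function
$$N(y)=-\log\mathbb P(|X|\ge y)\in[0,\infty].$$
It is nondecreasing, it vanishes at $0$, and it is convex by Prékopa's theorem. The next two lemmas are essentially due to Bobkov and Nazarov [17] and to Latała [15], respectively.

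**Lemma 5.** We have $N(2y)\ge\|y\|_1$, and
$$\|X_t\|_p\le C(\sqrt p\|t\|_2+p\|t\|_\infty)\qquad(t\in\ell_2,\ p\ge1).\tag{2.1}$$

*Proof.* The density $g_i$ of $|X_i|$ is nonincreasing. Hence $1=\mathbb EX_i^2\ge1/(3g_i(0+)^2)$, so $g_i(0+)\ge1/2$. The two-dimensional marginals have bounded densities. Thus, as $s\downarrow0$, convexity and Bonferroni's inequality give
$$sN(y)\ge N(sy)\ge\mathbb P(\exists i:|X_i|<sy_i)\ge s\sum_ig_i(0+)y_i-o(s).$$
This proves the first claim.

Integrating the joint tails shows that the mixed even moments of $X$ are at most those of $2\zeta$, where the $\zeta_i$ are independent symmetric exponential variables. All other mixed moments vanish. So $\|X_t\|_p\le2\|\zeta_t\|_p$ for even $p$ and finitely supported $t$. Bernstein's inequality and Fatou's lemma give (2.1). ∎

**Lemma 6.** Let $w\ge0$ have finite nonempty support $J$, and let $q$ be a real number with $|J|\le q\le N(2w)$. There is $s\ge0$, supported in $J$, such that $\langle s,w\rangle=1$ and $\|\langle s,|X|\rangle\|_q\le C$.

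*Proof.* The convex set $K=\{y\in\mathbb R_+^J:N(y)<q\}$ contains $0$ and is disjoint from $2w+\mathbb R_+^J$. Separating these two sets gives $s\ge0$ with $\langle s,w\rangle=1$ and $\langle s,y\rangle\le2$ on $K$. If $y\in\mathbb R_+^J$ and $\langle s,y\rangle=u\ge3$, then $3y/u\notin K$. Hence $N(y)\ge uq/3$ by convexity.

Suppose $\langle s,|X|\rangle\ge2u$. Then $\sum_{i\in J}\lfloor s_i|X_i||J|/u\rfloor\ge|J|$. So there are integers $k_i\ge0$ with sum $|J|$ such that $s_i|X_i|\ge k_iu/|J|$ for all $i\in J$. There are at most $4^{|J|}$ choices of $(k_i)$, and each corresponding event has probability at most $e^{-uq/3}$. Therefore
$$\mathbb P(\langle s,|X|\rangle\ge2u)\le4^qe^{-uq/3}\le e^{-uq/6}\qquad(u\ge9).$$
Integration finishes the proof. ∎

## 3. A shift inequality

For $u,v>0$ consider the power means of orders $\pm1/2$:
$$m_+(u,v)=\Big(\frac{\sqrt u+\sqrt v}2\Big)^2,\qquad m_-(u,v)=\frac{uv}{m_+(u,v)}.$$
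We apply them to vectors coordinatewise. They satisfy
$$m_-\le m_+\le\frac{u+v}2,\qquad m_-\le4u.\tag{3.1}$$

**Lemma 7.** Let $f,g,h_-,h_+$ be nonnegative, bounded, exponentially decaying Borel functions on $(0,\infty)^n$. If
$$f(u)^2g(v)^2\le h_-(m_-(u,v))\,h_+(m_+(u,v))^3\qquad\text{for all }u,v,$$
then $(\int f)^2(\int g)^2\le(\int h_-)(\int h_+)^3$.

*Proof.* First let $n=1$. We may assume that $F=\int f$ and $G=\int g$ are positive. Let $u(s),v(s)$, $0<s<1$, be the quantile functions of the densities $f/F$ and $g/G$. They are increasing, and $f(u)u'=F$ and $g(v)v'=G$ almost everywhere.

Put $z_\pm(s)=m_\pm(u(s),v(s))$. Since $\partial_um_+=\frac12(m_+/u)^{1/2}$ and $\partial_um_-=\frac12(m_-/u)^{3/2}$, the arithmetic-geometric mean inequality gives
$$z_+'\ge\Big(\frac{z_+}{\sqrt{uv}}\Big)^{1/2}\sqrt{u'v'},\qquad z_-'\ge\Big(\frac{z_-}{\sqrt{uv}}\Big)^{3/2}\sqrt{u'v'}.$$
As $z_+z_-=uv$, we get $z_-'(z_+')^3\ge(u'v')^2$.

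For every increasing function $z$ and every $h\ge0$ we have $\int h\ge\int_0^1h(z)z'\,ds$. Hence Hölder's inequality yields
$$\Big(\int h_-\Big)^{1/4}\Big(\int h_+\Big)^{3/4}\ge\int_0^1\big(h_-(z_-)z_-'\big)^{1/4}\big(h_+(z_+)z_+'\big)^{3/4}ds\ge\sqrt{FG}.$$

For general $n$, fix the last coordinates of $u$ and $v$ and apply the induction hypothesis to the four sections. This shows that the four one-dimensional marginals satisfy the hypothesis of the lemma. Now apply the case $n=1$. ∎

**Lemma 8 (shift inequality).** Let $X\in\mathcal U$ take values in $\mathbb R^n$, and let $y\ge0$ satisfy $N(2y)<\infty$. Let $\phi,G\ge0$ be bounded Borel functions on $\mathbb R_+^n$ such that $G(z)\ge\phi(x)^2$ whenever $y\le z\le y+4x$. Then
$$\big(\mathbb E\phi(|X|)\big)^2\le e^{2N(2y)}\,\mathbb EG(|X|).$$

*Proof.* The density $\rho$ of $|X|$ is log-concave, coordinatewise nonincreasing, bounded and exponentially decaying. By (3.1),
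$$\rho(y+m_\pm(u,v))\ge\rho\Big(y+\frac{u+v}2\Big)\ge\sqrt{\rho(u)\rho(2y+v)},$$
and $G(y+m_-(u,v))\ge\phi(u)^2$. So Lemma 7 applies to
$$f=\phi\rho,\qquad g=\rho(2y+\cdot),\qquad h_-=(G\rho)(y+\cdot),\qquad h_+=\rho(y+\cdot).$$
It remains to note that $\int g=e^{-N(2y)}$, $\int h_-\le\mathbb EG(|X|)$ and $\int h_+\le1$. ∎

## 4. A selector theorem for dependent random sets

All random variables in this section take finitely many values. We write $H$, $I$ and $D$ for entropy, mutual information and relative entropy, with natural logarithms. We use the chain rule, data processing, and the variational formula
$$D(q\|\pi)=\sup_h\{\mathbb E_qh-\log\mathbb E_\pi e^h\}.$$
We also use repeatedly that random sets $R\subset A$ satisfy $H(R\mid A)\le\mathbb E|A|$.

Let $U,V$ be random subsets of a finite set $\mathcal E$, and let $\nu$ be the law of $U$. Let $\kappa:2^{\mathcal E}\to[0,\infty]$ be a *cost*, with $\kappa(\emptyset)=0$ and $\kappa(A)\ge|A|$. Assume that
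$$\Big(\mathbb E\min_{A\subset Z\subset A\cup U}\sqrt{g(Z)}\Big)^2\le e^{\kappa(A)}\,\mathbb Eg(V)\tag{4.1}$$
for every set $A$ of finite cost and every $g:2^{\mathcal E}\to(0,\infty)$.

**Theorem 9.** Let $\Omega$ be finite. For $\omega\in\Omega$, let $A_\omega\subset\mathcal E$ and let $a_\omega$ be a finite nonnegative measure carried by $A_\omega$. Let $p>0$, $\sigma\ge0$ and $M\ge\mathbb E\max_\omega a_\omega(U)$. Suppose that, for every $\omega$,
$$a_\omega(A)\le\sigma(1+\kappa(A)/p)\quad\text{for all }A\subset A_\omega\text{ of finite cost},\tag{4.2}$$
and that $a_\omega(A_\omega)>48M+6\sigma$.

Then there is a family $\mathcal W$ of sets of cost at least $p$ such that every $A_\omega$ contains a member of $\mathcal W$, and
$$\sum_{W\in\mathcal W}e^{-82\kappa(W)}\le1.$$

We call such a family a *small cover*. Assumption (4.1) is used only in the following lemma.

**Lemma 10.** Let $A$ be a random subset of $\mathcal E$ with $\mathbb E\kappa(A)<\infty$, and let $\nu'\ll\nu$ be a probability law. Then $A$ can be coupled with a random set $U'$ of law $\nu'$ so that
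$$I\big(A;(U',A\setminus U')\big)\le2D(\nu'\|\nu)+2\mathbb E\kappa(A).$$

*Proof.* Let $\pi$ be the law of $V$, and fix a set $B$ of finite cost. Consider all pairs $(U',Z)$ with $U'\sim\nu'$ and $B\subset Z\subset B\cup U'$. The possible laws of $Z$ form a compact convex set $\mathcal Q_B$.

For $h:2^{\mathcal E}\to\mathbb R$ put $h_B(u)=\min_{B\subset Z\subset B\cup u}h(Z)$. By the minimax theorem,
$$\min_{q\in\mathcal Q_B}D(q\|\pi)=\sup_h\{\mathbb E_{\nu'}h_B-\log\mathbb E_\pi e^h\}.$$
The variational formula and (4.1) give
$$\mathbb E_{\nu'}h_B\le2D(\nu'\|\nu)+2\log\mathbb E_\nu e^{h_B/2}\le2D(\nu'\|\nu)+\kappa(B)+\log\mathbb E_\pi e^h.$$
So one of the pairs satisfies $D(\operatorname{law}Z\,\|\,\pi)\le2D(\nu'\|\nu)+\kappa(B)$.

Let $A_0$ have the law of $A$. Given $A_0=B$, sample such a pair $(U',Z)$. Then $U'\sim\nu'$, and
$$I(A_0;Z)\le\mathbb ED\big(\operatorname{law}(Z\mid A_0)\,\|\,\pi\big)\le2D(\nu'\|\nu)+\mathbb E\kappa(A).$$

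Now sample $A$ from the conditional law of $A_0$ given $Z$, conditionally independently of $(A_0,U')$. Then $(A,Z)$ has the law of $(A_0,Z)$, so $A\subset Z\subset A_0\cup U'$. Hence $R=A\setminus U'$ is a subset of $A_0$, and
$$I(A;(U',R))\le I(A;(U',A_0))+H(R\mid A_0)\le I(A;Z)+\mathbb E|A_0|.$$
Since $I(A;Z)=I(A_0;Z)$ and $\mathbb E|A_0|\le\mathbb E\kappa(A)$, the lemma follows. ∎

**Proof of Theorem 9.** Sets of infinite cost can be added to a cover for free. We may therefore discard every $\omega$ for which $A_\omega$ has a subset of infinite cost. Suppose that the remaining family has no small cover.

*Step 1: duality.* Order each $A_\omega$ by decreasing $a_\omega$-weight, breaking ties arbitrarily. For $W\subset A_\omega$ let $\ell_\omega(W)$ be the rank of the last element of $W$, with $\ell_\omega(\emptyset)=0$. Then $\ell_\omega$ is subadditive, $|W|\le\ell_\omega(W)$, and
$$\sum_{\emptyset\ne W\subset A_\omega}e^{-2\ell_\omega(W)}\le\sum_{l\ge1}2^{l-1}e^{-2l}<1.\tag{4.3}$$
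Let $\mathcal C=\{W:p\le\kappa(W)<\infty\}$. For $W\in\mathcal C$ put
$$Q(\omega,W)=\mathbf 1_{\{W\subset A_\omega\}}\,e^{82\kappa(W)-2\ell_\omega(W)}.$$

Let $m$ be a probability measure on $\mathcal C$. The family $\{W\in\mathcal C:m(W)\ge e^{-82\kappa(W)}\}$ satisfies the cost conditions of a small cover, so some $A_\omega$ contains none of its members. For this $\omega$, (4.3) gives $\sum_Wm(W)Q(\omega,W)\le1$. By the minimax theorem there is a probability measure $\mu$ on $\Omega$ with
$$\mathbb E_\mu Q(\omega,W)\le1\qquad\text{for all }W\in\mathcal C.\tag{4.4}$$
If $\mathcal C$ is empty, any $\mu$ will do.

From now on $\omega$ is random with law $\mu$. A *selection* is a random set $A\subset A_\omega$, jointly distributed with $\omega$. Define its *price* by
$$\Pi(A)=I(\omega;A)+2\mathbb E\ell_\omega(A).$$
Let $\mu_W$ be the law of $\omega$ given $A=W$. For $W\in\mathcal C$, (4.4) and the variational formula give
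$$82\kappa(W)-2\mathbb E_{\mu_W}\ell_\omega(W)=\mathbb E_{\mu_W}\log Q(\omega,W)\le D(\mu_W\|\mu).$$
The other values of $A$ have cost less than $p$. Averaging, we find that every selection satisfies
$$\mathbb E\kappa(A)\le\Pi(A)/82+p.\tag{4.5}$$

*Step 2: two optimization problems.* For $r\ge0$ put
$$\Phi(r)=\max_A\big\{\mathbb Ea_\omega(A)-r\Pi(A)\big\},$$
$$\Psi(r)=\max_{(W,U)}\big\{\mathbb Ea_\omega(W)-r\big(\Pi(W)+I(U;W)\big)\big\}.$$
The first maximum is over all selections. The second is over all joint laws of $(\omega,W,U)$ with $\omega\sim\mu$, $U\sim\nu$ and $W\subset A_\omega\cap U$.

The maxima exist by compactness. Both functions are nonnegative, nonincreasing, convex and Lipschitz. Moreover,
$$\Phi(0)=\mathbb Ea_\omega(A_\omega),\qquad\Psi(0)\le M.$$
At a point of differentiability, every maximizer satisfies $-\Phi'=\Pi(A)$, respectively $-\Psi'=\Pi(W)+I(U;W)$.

Put $B_\omega(r)=\{e\in A_\omega:a_\omega(\{e\})>16r\}$ and $\beta(r)=\mathbb E|B_\omega(r)|$. We claim that, for almost every $r>0$,
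$$-\Phi'(r)\le-12\Psi'(r/2)+82p+8\beta(r).\tag{4.6}$$

*Step 3: proof of (4.6).* Let $A$ be optimal for $\Phi(r)$ and let $(W,U)$ be optimal for $\Psi(r/2)$. Put $\bar\kappa=\mathbb E\kappa(A)$. Realize $A$ and $W$ as conditionally independent given $\omega$.

For each value $w$ of $W$, apply Lemma 10 to the law of $A$ given $W=w$ and to $\nu'=\operatorname{law}(U\mid W=w)$. Use these couplings to generate $U'$ from $(W,A)$, conditionally independently of $\omega$. Then $(W,U')$ has the law of $(W,U)$. In particular $U'\sim\nu$ and $W\subset U'$. With $R=A\setminus U'$, averaging over $w$ gives
$$\eta:=I\big(A;(U',R)\mid W\big)\le2I(U;W)+2\bar\kappa.\tag{4.7}$$

First test the optimality of $(W,U)$ against $(W',U')$, where $W'=W\cup(A\cap U')$. The two conditional independence properties give
$$I(\omega;W')\le I(\omega;(W,A))\le I(\omega;W)+I(\omega;A).$$
Hence $\Pi(W')\le\Pi(W)+\Pi(A)$. Since $W'$ is a function of $(W,A,R)$, we also have
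$$I(U';W')\le I(U';W)+I(U';A\mid W)+H(R\mid A)\le I(U;W)+\eta+\bar\kappa.$$
Optimality therefore implies
$$\mathbb Ea_\omega(W'\setminus W)\le\frac r2\big(\Pi(A)+\eta+\bar\kappa\big).\tag{4.8}$$

Next test the optimality of $A$ against $A'=(W\cup R)\cap B_\omega(r)$. Given $W$, the variables $\omega,A,R$ form a Markov chain, so $I(\omega;R\mid W)\le\eta$. Thus
$$I(\omega;A')\le I(\omega;(W,R))+H(A'\mid W,R)\le I(\omega;W)+\eta+\mathbb E|W|+\bar\kappa.$$
The set $B_\omega(r)$ is an initial segment of $A_\omega$, so $\ell_\omega(A')\le|B_\omega(r)|$. It follows that
$$\Pi(A')\le\Pi(W)+\eta+\bar\kappa+2\beta(r).\tag{4.9}$$
Every element of $A$ lies in $A'$, in $W'\setminus W$, or outside $B_\omega(r)$. Optimality of $A$ now gives
$$r\big(\Pi(A)-\Pi(A')\big)\le\mathbb Ea_\omega(A)-\mathbb Ea_\omega(A')\le\mathbb Ea_\omega(W'\setminus W)+16r\bar\kappa.$$

Insert (4.8) and (4.9), and then (4.7):
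$$\Pi(A)\le2\Pi(W)+3\eta+35\bar\kappa+4\beta(r)\le6\big(\Pi(W)+I(U;W)\big)+41\bar\kappa+4\beta(r).$$
By (4.5), $41\bar\kappa\le\Pi(A)/2+41p$. This proves (4.6).

*Step 4: integration.* Put $r_0=\sigma/(82p)$. By (4.2) and (4.5), every selection satisfies $\mathbb Ea_\omega(A)\le2\sigma+r_0\Pi(A)$. Thus $\Phi(r_0)\le2\sigma$. Also $\int_0^\infty\beta(r)\,dr=\Phi(0)/16$. Integrating (4.6) over $(0,r_0)$ gives
$$\Phi(0)-2\sigma\le24M+\sigma+\Phi(0)/2.$$
Hence $\mathbb Ea_\omega(A_\omega)\le48M+6\sigma$, a contradiction. ∎

## 5. Small covers and symmetrization

Let $\mathbb L$ be the countable set of finitely supported vectors with nonnegative integer coordinates. For nonempty $T\subset\ell_2$ and $x\ge0$ put $f_T(x)=\sup_{t\in T}\langle|t|,x\rangle$.

Let $0<\delta\le1/2$. Let $(\delta_i)$ be independent $\{0,1\}$-valued variables of mean $\delta$, independent of $X$. Put
$$\lambda=2\log(e/\delta),\qquad M_\delta(T)=\mathbb E\sup_{t\in T}\sum_i|t_i|\delta_i|X_i|.$$

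**Proposition 11.** Let $X\in\mathcal U$, $p\ge1$ and $\sigma\ge0$. Suppose that $f_T(y)\le\sigma(1+N(2y)/p)$ for all $y\in\mathbb L$ with $N(2y)<\infty$. Then there is $\mathcal W\subset\mathbb L$ such that:

1. $N(2w)\ge p$ for all $w\in\mathcal W$, and $\sum_{w\in\mathcal W}e^{-82\lambda N(2w)}\le1$;
2. every $y\in\mathbb L$ with $f_T(y)>192M_\delta(T)+6\sigma$ satisfies $y\ge w$ for some $w\in\mathcal W$.

*Proof.* Condition 1 defines a closed subset of the compact space $\{0,1\}^{\mathbb L}$. So does condition 2 for each fixed $y$, since only finitely many $w$ lie below $y$. It therefore suffices to treat a finite set $\Omega$ of vectors $y$ as in condition 2.

Represent $y\in\mathbb L$ by its graph $\operatorname{gr}y=\{(i,y_i):y_i\ge1\}$, and let $\mathcal E=\bigcup_{y\in\Omega}\operatorname{gr}y$. Only finitely many coordinates of $X$ are now involved. If $A\subset\mathcal E$ is the graph of some $y\in\mathbb L$, put $\kappa(A)=\lambda N(2y)$. Otherwise put $\kappa(A)=\infty$. Lemma 5 gives $\kappa(A)\ge|A|$.

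Let $(\tau_i)$ be independent, and independent of $X$, with $\mathbb P(\tau_i=k)=(1-\delta)\delta^k$ for $k\ge0$. We may take $\delta_i=\mathbf 1_{\{\tau_i\ge1\}}$. Define
$$\Theta(x,\tau)=\mathcal E\cap\{(i,\tau_i):1\le\tau_i\le x_i\},\qquad U=\Theta(4|X|,\tau),\qquad V=\Theta(|X|,\tau).$$

We check (4.1). Let $A=\operatorname{gr}y\subset\mathcal E$ have finite cost, and let $J$ be the support of $y$. Let $\tau^y$ agree with $y$ on $J$ and with $\tau$ elsewhere. If $y\le z\le y+4x$, then
$$A\subset\Theta(z,\tau^y)\subset A\cup\Theta(4x,\tau).$$
For fixed $\tau$, Lemma 8 therefore applies to
$$G(z)=g(\Theta(z,\tau^y)),\qquad\phi(x)=\min_{A\subset Z\subset A\cup\Theta(4x,\tau)}\sqrt{g(Z)}.$$
Average over $\tau$ and use Jensen's inequality. The left side of (4.1) is then at most
$$e^{2N(2y)}\,\mathbb E[g(V)\mid\tau_J=y_J]\le e^{2N(2y)}\delta^{-2\|y\|_1}\,\mathbb Eg(V)\le e^{\lambda N(2y)}\,\mathbb Eg(V).$$
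Here we used $\mathbb P(\tau_J=y_J)\ge\delta^{2\|y\|_1}$ and Lemma 5.

For $y\in\Omega$ choose $t\in T$ with $\langle|t|,y\rangle>192M_\delta(T)+6\sigma$. Put $A_y=\operatorname{gr}y$, and let $a_y$ give mass $|t_i|y_i$ to $(i,y_i)$. Then $a_y(U)\le4\sum_i|t_i|\delta_i|X_i|$. Apply Theorem 9 with $M=4M_\delta(T)$ and with $\lambda p$ in place of $p$. The members of the resulting cover that lie in some $A_y$ are graphs of vectors $w\le y$. These vectors form $\mathcal W$. ∎

**Proof of Theorem 3.** By monotone convergence and (F2), we may assume that $T$ and $\mathbb I$ are finite. Put $L=\max_{t\in T}\|t\|_1$. By Lemma 5, $f_T(y)\le LN(2y)$. So Proposition 11 applies with $p=1$ and $\sigma=L$.

For $u>0$ we have $f_T(|X|)\le u\big(f_T(\lfloor|X|/u\rfloor)+L\big)$. For $u\ge164\lambda$ and $w\in\mathcal W$, convexity and $N(2w)\ge1$ give
$$N(uw)\ge\frac u2N(2w)\ge82\lambda N(2w)+\frac u2-82\lambda.$$
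Consequently
$$\mathbb P\Big(f_T(|X|)>u\big(192M_\delta(T)+7L\big)\Big)\le\sum_{w\in\mathcal W}e^{-N(uw)}\le e^{82\lambda-u/2}.$$
Integrating in $u$, we obtain
$$S_X^+(T)\le165\lambda\big(192M_\delta(T)+7L\big).\tag{5.1}$$

A centered variable with values in $[-1,1]$ is dominated in convex order by a random sign. Apply this to each $\delta_i-\delta$, conditionally on $X$, and then use (F2):
$$M_\delta(T)\le\delta S_X^+(T)+\mathbb E\max_{t\in T}\sum_i\varepsilon_i|t_i||X_i|\le\delta S_X^+(T)+S_X(T).$$
Since $\lambda\delta\to0$ as $\delta\to0$, we can fix a universal $\delta$ with $165\cdot192\,\lambda\delta\le1/2$. Insert the last bound in (5.1) and absorb $S_X^+(T)/2$, which is finite. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** If $T\subset T_1+T_2$, then (2.1) and (F3) give
$$S_X(T)\le S_X^+(T_1)+C\gamma_{\exp}(T_2).$$

For the converse we may assume $b(T)<\infty$, since otherwise $S_X(T)=\infty$ for every $X\in\mathcal U$. Take $a,v$ from (F4), and put $T_1=a(T)$ and $T_2=v(T)$. These sets do not depend on $X$, and
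$$\sup_{x\in T_1}\|x\|_1+\gamma_{\exp}(T_2)\le Cb(T)\le CS_X(T).$$
Since $T_1\subset T-T_2$, symmetry and (F3) give $S_X(T_1)\le S_X(T)+S_X(T_2)\le CS_X(T)$. Theorem 3 now gives $S_X^+(T_1)\le CS_X(T)$. ∎

**Proof of Theorem 2.** We have $\|X_s-X_t\|_1\le2S_X(T)$ for $s,t\in T$. So, by (F1), the number $R=S_X(T)+\sup_{t\in T}\|X_t\|_p$ is finite. The case $R=0$ is trivial, and by scaling we assume $R=1$.

Write $t=a(t)+v(t)$ as in the preceding proof. Take nearly optimal partitions for the two terms of $\gamma_{\exp}(v(T))$. Intersect them, shift the index by one, and pull them back to $T$. By (2.1), the resulting admissible sequence $(\mathcal A_k)$ satisfies
$$\sum_{k\ge0}\Delta_k(t)\le C,\qquad\text{where }\Delta_k(t)=\sup_{s,s'\in\mathcal A_k(t)}\|X_{v(s)-v(s')}\|_{2^k}.$$
Choose one point in each cell, and let $\pi_k(t)$ be the point chosen in $\mathcal A_k(t)$. Fix $m$ with $p\le2^m<2p$. Then, with convergence in $\ell_2$,
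$$t=\pi_m(t)+\sum_{k\ge m}d_k(t)+a'(t),\tag{6.1}$$
where $d_k(t)=v(\pi_{k+1}(t))-v(\pi_k(t))$ and $a'(t)=a(t)-a(\pi_m(t))$.

We construct three families of vectors $s$, one for each term of (6.1). Each $s$ receives a label $q(s)\ge p$ such that $\|X_s\|_{q(s)}\le C$.

*First family.* Take the points $\pi_m(t)$, with label $p$. There are at most $4^p$ of them.

*Second family.* For $k\ge m$ and $d_k(t)\ne0$, take $d_k(t)/\|X_{d_k(t)}\|_{2^k}$, with label $2^k$. There are at most $4^{2^k}$ such vectors for each $k$. Since $\|X_{d_k(t)}\|_{2^k}\le\Delta_k(t)$, the series in (6.1) lies in $C$ times their closed absolutely convex hull.

*Third family.* Put $T'=a'(T)$. By the proof of Theorem 1 and by (6.1),
$$S_X^+(T')\le C,\qquad\sup_{h\in T'}\|h\|_1\le C,\qquad\sup_{h\in T'}\|X_h\|_p\le C.$$
Let $h\in T'$, and let $y\in\mathbb L$ have support $J$ and $N(2y)<\infty$. Put $q=\max\{p,N(2y)\}\ge|J|$. By unconditionality,
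$$\mathbb P\Big(\sum_{i\in J}h_iX_i\ge\langle|h|,y\rangle\Big)\ge2^{-|J|}e^{-N(y)}\ge e^{-2q}.$$
Hence $\langle|h|,y\rangle\le e^2\|X_h\|_q\le Cq/p$ by (F2) and (F1). So Proposition 11 applies to $T'$ with $\delta=1/2$ and $\sigma=C$, and $M_{1/2}(T')\le S_X^+(T')\le C$. Let $\mathcal W$ be the resulting family.

For $w\in\mathcal W$ put $q_w=N(2w)$ if this is finite. Enumerate the remaining members as $w^1,w^2,\dots$, and put $q_{w^l}=p+\|w^l\|_1+l$. Lemma 6 gives a vector $s_w$ for the pair $(w,q_w)$. The third family consists of all coordinatewise sign changes of the vectors $s_w$, with labels $q_w$. Each $w$ contributes at most $2^{q_w}$ vectors.

Suppose $x\in\ell_2$ satisfies $|\langle s,x\rangle|\le1/2$ for all $s$ in this family. Then $\langle s_w,|x|\rangle\le1/2$ for all $w\in\mathcal W$. So the vector $\lfloor|x|\rfloor\in\mathbb L$ dominates no member of $\mathcal W$. For $h\in T'$ it follows that
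$$|\langle h,x\rangle|\le f_{T'}(\lfloor|x|\rfloor)+\|h\|_1\le C.$$
By the bipolar theorem, $T'$ lies in $2C$ times the closed absolutely convex hull of the third family.

*Enumeration.* The counts above and condition 1 of Proposition 11 show that $\sum_se^{-C_1q(s)}\le1$ for a universal $C_1$, where the sum runs over all three families. Enumerate the vectors as $s_1,s_2,\dots$ in order of nondecreasing label. Then $\log j\le C_1q(s_j)$, and (F1) gives $\|X_{s_j}\|_{p+\log j}\le C$. If the list is finite, pad it with zeros. After multiplying all $s_j$ by a universal constant, (6.1) gives the required inclusion.

*Proof of (1.2).* Applying this result to $T-T$ with $p=2$ bounds the infimum in (1.2) by $CS_X(T)$. For the reverse bound, Markov's inequality and a union bound show that arbitrary random variables $Z_j$ satisfy
$$\mathbb E\sup_j|Z_j|\le C\sup_j\|Z_j\|_{\log(e+j)}.\tag{6.2}$$
Finally, $|X_t|\le\sup_j|X_{s_j}|$ almost surely for each $t\in\overline{\operatorname{conv}}\{\pm s_j\}$. ∎

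**Proof of Corollary 4.** Let $Y'$ be an independent copy of $Y$. Then $(Y-Y')/2$ satisfies the hypothesis, and $\mathbb E\varphi(Y)\le\mathbb E\varphi(Y-Y')$. So we may assume that $Y$ is symmetric. By (F1), $\|Y_t\|_p\le C\|X_t\|_p$ for all $p\ge1$. Theorem 2 and (6.2) give a universal $C_0$ such that
$$S_Y(T)\le C_0S_X(T)\qquad\text{for all finite }T.\tag{6.3}$$

We now use the tensor power trick, as in [8, 18]. Let $\mathbf X=(X^1,\dots,X^m)$ and $\mathbf Y=(Y^1,\dots,Y^m)$ consist of independent copies. Then $\mathbf X\in\mathcal U$. Expanding even moments shows that $(\mathbf X,\mathbf Y)$ satisfies the hypothesis, so (6.3) holds for this pair too.

By monotone convergence it suffices to treat a finite maximum $\varphi(x)=\max_k(\langle t_k,x\rangle-\beta_k)$. Let $k(x)$ be the first maximizing index, and put $\bar\beta=\mathbb E\beta_{k(Y)}$. For $\epsilon>0$ let
$$T_m=\Big\{(t_{k_1},\dots,t_{k_m}):\sum_l\beta_{k_l}\le m(\bar\beta+\epsilon)\Big\}.$$
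Then
$$C_0S_{\mathbf X}(T_m)\le m\big(\mathbb E\varphi(C_0X)+\bar\beta+\epsilon\big).$$

By the law of large numbers, $(t_{k(Y^l)})_{l\le m}$ belongs to $T_m$ with probability tending to one. The variables $m^{-1}\max_{t\in T_m}\mathbf Y_t$ are bounded in $L^2$, so the complementary event is negligible. Hence
$$\liminf_{m\to\infty}m^{-1}S_{\mathbf Y}(T_m)\ge\mathbb E\langle t_{k(Y)},Y\rangle=\mathbb E\varphi(Y)+\bar\beta.$$
Apply (6.3) and let $\epsilon\to0$. ∎

## 7. Scope of the results

**Independent variables with log-concave tails are included.** Let the $Y_i$ be as in [2], where the normalization gives $\mathbb EY_i^2\asymp1$. Let the $X_i$ be independent with the log-concave densities
$$u\mapsto\frac{\mathbb P(|Y_i|\ge|u|)}{2\mathbb E|Y_i|}.$$
Since $\mathbb P(|Y_i|\ge u+s)\le\mathbb P(|Y_i|\ge u)\mathbb P(|Y_i|\ge s)$, the variable $|X_i|$ is stochastically smaller than $|Y_i|$. On the other hand, $|X_i|$ has the law of a size-biased copy of $|Y_i|$ multiplied by an independent uniform variable $\theta_i$ on $[0,1]$. So it is stochastically larger than $\theta_i|Y_i|$.

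By contraction and Jensen's inequality, replacing $Y$ by $X$ changes $S$, $S^+$ and the $L^p$ norms of linear forms by a factor of at most $2$. Normalizing $X$ costs another universal factor. Thus Theorems 1 and 2 imply (1.1) and (1.2) in the setting of [2].

**The marginals do not determine the supremum.** Let $X$ be uniform on a product of $k$ unit balls of $\ell_1^m$. (Normalization plays no role here.) Let $T$ be the dual ball of the norm $\max_{l\le k}\|x^{(l)}\|_1$. Then $S_X(T)\le1$. If $X^*$ has independent coordinates with the same marginals, then $S_{X^*}(T)\to m$ as $k\to\infty$. In particular, the partition functional of [2, Theorem 1.2] cannot describe $S_X(T)$ on $\mathcal U$.

**Theorem 1 needs unconditionality.** Let $T$ be the set of rows of an $n\times n$ Hadamard matrix, normalized to unit length. Put $X=\sum_{t\in T}\xi_tt$, where the $\xi_t$ are independent and uniform on $[-\sqrt3,\sqrt3]$. This vector is symmetric, isotropic and log-concave, and $S_X(T)\le\sqrt3$. The right side of (1.1) is at least $c\,b(T)$. By Sudakov minoration for Bernoulli processes [7], $b(T)\ge c\sqrt{\log n}$.
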